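\documentclass[cmp]{svjour}

\usepackage{latexsym}
\usepackage{amsmath}
\usepackage{amsfonts}

\begin{document}

\title{Relevant Perturbations of Conformal Field Theories and Segal's Axioms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\institute{}

\maketitle

\begin{abstract} We prove that the renormalized perturbation series
for any relevant perturbation of a unitary two dimensional
conformal field theory converges, on every closed surface and for
every value of the coupling constant. For real coupling, the sum is
the partition function of a unitary quantum field theory satisfying
Segal's axioms.
\end{abstract}

\section{Introduction}\label{intro}

We fix a unitary two dimensional conformal field theory $Z$ in the
sense of Segal (\cite{Segal}), and a real spinless field $\Phi$ of
this theory which is relevant, i.e.\ has scaling dimension
$\Delta<2$. We allow $\Phi$ to be a sum of such fields, in which case
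$\Delta$ is the largest dimension that occurs.

On a closed Riemannian surface $M$, the perturbed theory should have
the partition function
\begin{equation}\Big\langle\exp\Big(-\lambda\int_M\Phi\,dA\Big)\Big\rangle ,\label{heur}\end{equation}
where the bracket is the unnormalized expectation of the conformal
theory. This is how physicists define a quantum field theory with a
given short distance limit (\cite{Z1}). In general there is no
measure behind the bracket, and (\ref{heur}) stands for the series
\begin{equation}Z_{\lambda}(M)=\sum_{n\ge0}\frac{(-\lambda)^n}{n!}\int_{M^n}
\langle\Phi(x_1)\cdots\Phi(x_n)\rangle .\label{series}\end{equation}
For $\Delta\ge1$ the integrals diverge and must be renormalized. The
number of orders in which new divergences can appear grows without
bound as $\Delta\uparrow2$. It has long been expected that such
expansions nevertheless converge in finite volume (see e.g.\
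\cite{Z2}).

We will prove that the renormalized series is an entire function of
$\lambda$, of order at most $2/(2-\Delta)$ (Corollary \ref{entire}).
Our main result is that for every real $\lambda$ its sum is the
partition function of a unitary quantum field theory, in which
surfaces can be cut and sewn along arbitrary smooth closed curves
(Theorem \ref{main}). The energy levels on a circle are then real
analytic in $\lambda$ (Corollary \ref{levels}). Nothing is assumed
about $Z$ beyond the axioms. When $Z$ is the free field with values
in a circle, we obtain Segal's axioms for the sine-Gordon model in the
whole range $\beta^2<8\pi$.

For interacting theories, Segal's axioms have been established one
model at a time, starting from a Gaussian measure: for $P(\phi)_2$ by
Pickrell (\cite{Pickrell}, see also \cite{Lin}), for Liouville theory
in \cite{GKRV}, and for $\phi^4_3$ on cylinders in \cite{BG}.
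Convergence of conformal perturbation theory for strongly relevant
fields is treated in \cite{CF}. For the construction of the
sine-Gordon model see \cite{F} when $\beta^2<4\pi$,
\cite{BGN,NRS,DH} for larger $\beta$, and \cite{GP} for recent work
on its local observables. We know of no earlier general construction
for $1\le\Delta<2$.

The paper is organized as follows.

Section \ref{prelim} contains the two sets of axioms, conformal and
Riemannian.

In section \ref{obs} we show that conformal amplitudes grow at most
exponentially with the area. This takes the place of the stability
estimates of constructive field theory. The proof uses reflection
positivity twice, in the spirit of chessboard estimates (\cite{FILS}).
The bound controls products of observables, which are organized as
in a factorization algebra (\cite{CG}).

In section \ref{part} we renormalize the terms of (\ref{series}) by
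Speer's method (\cite{Speer}; see \cite{DZ} for manifolds), and sum
the series. The point is that locality propagates bounds from
finitely many orders to all orders, much as in Lyons' extension
theorem for rough paths (\cite{Lyons}). The weighting of connected
sets is borrowed from Brydges and Yau (\cite{BY}).

In section \ref{sew} we construct the Hilbert spaces and operators.
We switch off the interaction in a thin strip along the boundary, and
compensate with boundary counterterms, an idea which in perturbation
theory goes back to Symanzik (\cite{Sym}). Appendix A collects the
geometric facts that we use.

\section{Preliminaries}\label{prelim}

Surfaces are smooth and oriented, and their boundary circles are
smoothly parameterized by $S^1$. A circle is outgoing or incoming
according to whether its parameterization is or is not compatible
with the orientation of the surface. We write $\bar\Sigma$ for
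$\Sigma$ with the opposite orientation and the same parameterizations.

Given a complex Hilbert space $\mathcal H$, let $\mathcal
H(\partial\Sigma)$ be the Hilbert tensor product with a factor
$\mathcal H$ for each outgoing circle and a factor $\bar{\mathcal H}$
for each incoming circle. If two surfaces share some boundary circles,
outgoing for one and incoming for the other, we can contract the
corresponding factors. By the Cauchy-Schwarz inequality,
\begin{equation}\Vert w_2\circ w_1\Vert\le\Vert w_2\Vert\,\Vert w_1\Vert .\label{CS}\end{equation}

Bounded geometry is defined in Appendix A. A metric $g$ has a property
`at scale $r$' if $r^{-2}g$ has that property.

\subsection{Segal's definitions}

We state the conformal axioms in terms of metrics, so that the
projective ambiguity in \cite{Segal} becomes the Weyl anomaly.

\begin{definition}\label{cft} A unitary conformal field theory of
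central charge $c$ consists of a separable Hilbert space $\mathcal H$
and a vector $Z(\Sigma)=Z(\Sigma,g)\in\mathcal H(\partial\Sigma)$ for
each compact Riemannian surface, with the following properties.

(1) $Z$ is invariant under isomorphisms, depends smoothly on the
metric and the parameterizations, takes disjoint unions to tensor
products, and satisfies $Z(\bar\Sigma)=\overline{Z(\Sigma)}$.

(2) If circles in the interior of $\Sigma$ divide it into $\Sigma_1$
and $\Sigma_2$, then $Z(\Sigma)=Z(\Sigma_2)\circ Z(\Sigma_1)$.

(3) If $K$ and $k$ are the Gaussian and geodesic curvatures of $g$,
then
\begin{equation}Z(\Sigma,e^{2\sigma}g)=\exp\frac c{24\pi}\Big(\int_{\Sigma}
(|d\sigma|^2+2K\sigma)dA+2\int_{\partial\Sigma}k\sigma\,ds\Big)\,Z(\Sigma,g).\label{weyl}\end{equation}

(4) The vector $\Omega$ of the flat unit disc is nonzero. There are
commuting self-adjoint operators $L_0,\bar L_0\ge0$ such that the
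annulus bounded by the circles $qe^{i\theta}$ and $e^{i\theta}$, with
the metric $|dz/z|^2$, gives the operator $|q|^{-c/12}q^{L_0}\bar
q^{\bar L_0}$. Rotation of a parameterization acts by the same formula
with $|q|=1$. Reversal of a parameterization acts through an
antiunitary involution $\Theta$ of $\mathcal H$ commuting with $L_0$
and $\bar L_0$.
\end{definition}

It follows that $L=L_0+\bar L_0$ has discrete spectrum with finite
multiplicities, and that $L_0-\bar L_0$ has integer eigenvalues.

The basic example is the free field with values in a flat torus
(\cite{Segal,Gaw}). Its amplitudes are explicit sums of Gaussians
multiplied by zeta determinants, and (2) rests on the gluing formula
of \cite{BFK}. For the action $\frac12\int|d\phi|^2$ and the target
$\mathbb R/\frac{2\pi}{\beta}\mathbb Z$, the field $\cos\beta\phi$ has
dimension $\beta^2/4\pi$.

For theories which are not conformal we use germs, as in \cite{KS}. An
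object is a germ $S$ of a Riemannian surface along a closed
$1$-manifold with a chosen normal direction. A morphism
$\Sigma:S_0\to S_1$ is a compact Riemannian surface which continues
into these germs along its incoming and outgoing boundaries.
Reversing the orientation and the normal direction gives an object
$S^*$, and $\bar\Sigma$ is a morphism $S_1^*\to S_0^*$.

\begin{definition}\label{qft} A unitary quantum field theory assigns a
separable Hilbert space to each object, the same for $S$ and $S^*$,
and a trace class operator to each morphism, naturally with respect to
isometries. Sewing must go to composition, disjoint union to tensor
product, and $\Sigma\mapsto\bar\Sigma$ to the adjoint. The trace of the
operator of $\Sigma:S\to S$ must be the number assigned to the closed
surface obtained by sewing the two copies of $S$.
\end{definition}

\begin{remark} (a) Restricted to product germs, this is the primitive
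definition of \cite{Pickrell}, with product collars in place of
geodesic boundaries so that sewing preserves smoothness. Allowing all
germs meets the objection, recorded there, that a generic surface has
few closed geodesics along which to cut.

(b) The free field with values in $\mathbb R$ has continuous spectrum
and does not satisfy Definition \ref{cft}. Thus there is no conflict
with the divergence of perturbation theory for $P(\phi)_2$. We do not
treat marginal fields, complex metrics, or the infinite volume limit.
\end{remark}

\section{Observables and Their Norms}\label{obs}

\begin{proposition}\label{area} For each family of surfaces of bounded
geometry there is a constant $C$ such that
$\Vert Z(\Sigma)\Vert\le\exp(C\,{\rm Area}(\Sigma))$.
\end{proposition}

\begin{proof} By (\ref{weyl}), a conformal factor with bounded
derivatives changes $Z(\Sigma)$ by a factor $\exp O({\rm Area})$. So by
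(1) of Appendix A we may assume that the double $\hat\Sigma$ is smooth
and has bounded geometry. Since $\Vert Z(\Sigma)\Vert^2=Z(\hat\Sigma)$,
it suffices to consider a closed surface $M$.

Triangulate $M$ as in (2) of Appendix A, with $O({\rm Area}(M))$
triangles, and with edges that are radial near a coordinate disc $B_v$
around each vertex $v$. After another conformal change, the metric is
$|dz/z|^2$ near each $\partial B_v$. Let $M'$ be the complement of the
open discs, and $\hat M'$ its double. Then
\begin{equation}|Z(M)|\le\Vert Z(M')\Vert\prod_v\Vert Z(B_v)\Vert
=Z(\hat M')^{1/2}\prod_v\Vert Z(B_v)\Vert .\end{equation}
Each edge doubles to a smooth circle in $\hat M'$. These circles are
disjoint, and they cut $\hat M'$ into pairs of pants $P_T$, one for
each triangle $T$. Sewing them together one at a time and using
(\ref{CS}), we get $Z(\hat M')\le\prod_T\Vert Z(P_T)\Vert$. The $B_v$
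and $P_T$ range over precompact families, so their amplitudes are
uniformly bounded. \qed
\end{proof}

Let $M$ be a Riemann surface with a conformal metric. By a domain we
mean a compact subsurface with parameterized boundary. If a domain $U$
lies in the interior of another domain $U'$, contraction with the
amplitude of the region between them is a map $\mathcal H(\partial
U)\to\mathcal H(\partial U')$, which we call inclusion.

An \emph{observable} $O$ supported in a compact set $A$ is a family of
vectors $O_U\in\mathcal H(\partial U)$, indexed by the domains
containing $A$ in their interiors, and compatible with inclusions. The
unit observable is $U\mapsto Z(U)$. Observables with disjoint supports
have a product, determined by $(OO')_{U\sqcup U'}=O_U\otimes O'_{U'}$.
If $M$ is closed we write $\langle O\rangle=O_M$.

Under a conformal change of metric we multiply $O_U$ by the factor
which (\ref{weyl}) gives for $U$. The exponent is additive under
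cutting, so observables depend only on the complex structure.

The \emph{state} of $O$ on a coordinate disc $B$ is the vector
$O_B/\kappa\in\mathcal H$, where $Z(B)=\kappa\Omega$. It does not depend
on the metric. By (3) and (4), inclusion of concentric discs of radii
$\rho<r$ acts on states by $(\rho/r)^L$. Hence a vector $v$ with
$Lv=dv$ defines, in a given chart, an observable $v(z)$ supported at
the point $z$. Its state on the disc $B(z,r)$ is $r^{-d}v$.

Let $\mathcal F$ be the finite dimensional space spanned by the
eigenvectors with $L_0=\bar L_0<1$. These are the relevant spinless
fields, and we call $v$ real if $\Theta v=v$. Since spins are
integers, $\mathcal F$ contains the spectral subspace $\mathcal F_1$ on
which $L<1$.

\begin{lemma}\label{primary} If $v\in\mathcal F$ has dimension $d$ and
$g=e^{2\sigma}|dz|^2$, then $v_g=e^{-d\sigma(z)}v(z)$ is independent of
the chart.
\end{lemma}

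\begin{proof} Let $f$ embed the closed unit disc holomorphically in its
interior, with $f(0)=0$, and let $E_f$ be the inclusion map on states.
The maps $f_q(z)=f(qz)/q$ depend smoothly on $q$, $|q|\le1$, and
$q^{L_0}\bar q^{\bar L_0}E_{f_q}=E_fq^{L_0}\bar q^{\bar L_0}$. So the
component of $E_{f_q}v$ of weight $(h,\bar h)$ is $q^{d/2-h}\bar
q^{d/2-\bar h}$ times that of $E_fv$. This is smooth at $q=0$, while
$h,\bar h\ge0$ and $d<2$. Hence only $h=\bar h=d/2$ occurs, and
$E_fv=E_{f_0}v=|f'(0)|^dv$. \qed
\end{proof}

We write $\Vert O\Vert_{U,r}$ for the norm of $O_U$ computed at scale
$r$. Suppose that $U_1,\dots,U_k$ are disjoint domains inside $U$, and
that their complement in $U$ has bounded geometry at scale $r$. Then
Proposition \ref{area} gives
\begin{equation}\Vert O_1\cdots O_k\Vert_{U,r}\le\exp\big(Cr^{-2}{\rm Area}(U)\big)
\prod_j\Vert O_j\Vert_{U_j,r}.\label{prod}\end{equation}

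If $O$ is supported in a coordinate disc $B(p,r)$, we write $|O|_{p,r}$
for the norm of its state on $B(p,2r)$. This is comparable to $\Vert
O\Vert_{B(p,2r),r}$. Suppose that $O$ is supported in $B(q,\rho)$, where
$q\in B(p,\frac32r)$ and $\rho\le r/10$, and that its state on
$B(q,2\rho)$ has no components with $L<d$. Then
\begin{equation}|O|_{p,r}\le C(\rho/r)^d|O|_{q,\rho},\label{incl}\end{equation}
as one sees by factoring the inclusion through $B(q,r/4)$. This always
applies with $d=0$.

\section{Partition Functions}\label{part}

For a test function $F$ of $n$ points, put $\Vert F\Vert_r=\max_{k\le
N}r^k\sup|\nabla^kF|$. In estimates at a fixed order $n$, both $N$ and
the constants may depend on $n$ and may grow from line to line.

\begin{definition}\label{system} Let $V$ be a finite dimensional normed
space. A \emph{system of products} on $M$ is a sequence of symmetric
linear maps $T_n$ from $C_c^{\infty}(M^n,V^{\otimes n})$ to observables,
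with $T_0$ the unit, such that:

(a) if $F$ is supported in $A^n$, then $T_n(F)$ is supported in $A$,
and $F\mapsto T_n(F)_U$ is a vector valued distribution on the interior
of $U^n$;

(b) $T_{k+l}(F\otimes G)=T_k(F)T_l(G)$ if $F$ and $G$ are supported in
$A^k$ and $B^l$, where $A$ and $B$ are disjoint compact sets.

The system has \emph{exponent} $y>0$ if for each $n$, all sufficiently
small $r$, and all $F$ supported in some $B(p,r)^n$,
\begin{equation}|T_n(F)|_{p,r}\le Cr^{ny}\Vert F\Vert_r.\label{PC}\end{equation}
\end{definition}

Property (b) is the Euclidean form of the factorization condition of
Epstein and Glaser (\cite{EG}). We will apply it through the following
lemma.

\begin{lemma}\label{cut} Let $G$ be supported in
$B(p_1,\rho)\times\cdots\times B(p_n,\rho)$. There are a radius
$R\in[2\rho,20^n\rho]$, a partition $I_1,\dots,I_k$ of the variables,
and points $q_j$ among the $p_i$, with the discs $B(q_j,4R)$ disjoint,
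such that $G$ is the sum of a series of products
$G_1\otimes\cdots\otimes G_k$. Here $G_j$ is supported in
$B(q_j,R)^{I_j}$, and $\sum\prod_j\Vert G_j\Vert_R\le C\Vert
G\Vert_{\rho}$.
\end{lemma}

\begin{proof} Start with $R=2\rho$ and all the $p_i$ as centers. As
long as two of the discs $B(q_j,4R)$ meet, discard one of their centers
and multiply $R$ by $20$. At every stage each $B(p_i,\rho)$ lies in some
$B(q_j,R/2)$. When the process stops, expand $G$ in a Fourier series and
multiply by cutoff functions. \qed
\end{proof}

In particular the choice of the disc $B(p,2r)$ in (\ref{PC}) is
immaterial. Suppose that at scale $r\le1$ a domain $U$ has bounded
geometry and bounded area, and that the points in the support of $F$
lie in $U$ at a distance from $\partial U$ which is bounded below. Then
(\ref{PC}) implies
\begin{equation}\Vert T_n(F)\Vert_{U,r}\le Cr^{ny}\Vert F\Vert_r.\label{PCU}\end{equation}
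To see this, cut $F$ into boundedly many terms to which Lemma \ref{cut}
applies with $\rho$ a small multiple of $r$, and use (b) and
(\ref{prod}). The same holds with $ny$ replaced by any subadditive
sequence of exponents.

\subsection{Renormalized products}

Let $v_1,\dots,v_n\in\mathcal F$ have dimensions $d_1,\dots,d_n$. In the
plane, for complex parameters $s=(s_{ij})_{i<j}$, put
\begin{equation}R^s(z)=\prod_{i<j}|z_i-z_j|^{s_{ij}}\;v_1(z_1)\cdots v_n(z_n).\end{equation}
For a set $I$ of indices let $s_I$ be the sum of the $s_{ij}$ with
$i,j\in I$, and let $s_*$ be the sum of all the $s_{ij}$.

\begin{lemma}\label{mero} If the ${\rm Re}\,s_{ij}$ are large, $R^s$
extends continuously across the diagonals. As a distribution it is
meromorphic in $s$. Near a given configuration, its poles lie on a
locally finite set of hyperplanes $s_I={\rm const}$, where the points
indexed by $I$ coincide.
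\end{lemma}

\begin{proof} We use induction on $n$. Near a configuration whose points
are not all equal, $R^s$ is the product of two distributions of the same
kind with fewer points, and a smooth function which is entire in $s$.

To treat the remaining configurations, write $z_i=x+\tau u_i$, with
$\sum u_i=0$ and $\sum|u_i|^2=1$. Let $W^s(u)$ be the state of $R^s(u)$
on the unit disc. By translation and dilation covariance, the state of
$R^s(z)$ on $B(x,\tau)$ is $\tau^{s_*-\sum d_i}W^s(u)$. For $(x,\tau)$
near $(0,1)$, this expresses $W^s(u)$ as a smooth operator valued
function of $(x,\tau)$, applied to the state of $R^s(x+\tau u)$ on a
fixed disc of radius slightly less than $1$. Averaging over $(x,\tau)$
shows that $W^s$ is a meromorphic distribution in $u$.

If $F$ is supported where $\tau<\rho$, with $\rho$ small, then
$R^s(F)_U$ is a constant times
\begin{equation}\int E_x\int_0^{\rho}\tau^{s_*-\sum d_i+2n-3}\,(\tau/\rho)^L\,
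W^s\big(F(x+\tau\,\cdot\,)\big)\,d\tau\,d^2x,\end{equation}
where $E_x$ is the inclusion of $B(x,\rho)$ in $U$. Expand $F$ by
Taylor's formula in $\tau$. Since $L\ge0$ has discrete spectrum, this
gives the meromorphic continuation, and the new poles lie on
hyperplanes $s_*={\rm const}$. Continuity for large ${\rm Re}\,s_{ij}$
follows from the same scaling formula. \qed
\end{proof}

Let $f(s)$ have poles of this kind. Order the pairs $\{i,j\}$ as
$e_1,e_2,\dots$, and average $f$ over the torus $|s_{e_k}|=3^{-k}\eta$,
with $\eta$ small. The torus avoids the poles. The average is unchanged
if the radii are varied, as long as they stay small and each exceeds
the sum of the later ones. Averaging also over the orderings gives
Speer's finite part ${\rm ev}f$. It commutes with permutations and with
complex conjugation, and it is multiplicative on functions of disjoint
sets of variables. Variables which do not occur in the poles may be set
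to zero.

On a Riemannian surface, let $\mathbf d(x,x')$ be a symmetric function
which equals the distance near the diagonal, and is smooth and positive
off the diagonal. We define
\begin{equation}T_n(F\,v_1\otimes\cdots\otimes v_n)={\rm ev}\int_{M^n}F\,
\prod_{i<j}\mathbf d(x_i,x_j)^{s_{ij}}\prod_i(v_i)_g(x_i)\,dA(x_i).\label{Tn}\end{equation}
In a chart, $h(z,w)=\mathbf d(z,w)/|z-w|$ is smooth and positive, by (4)
of Appendix A, and (\ref{Tn}) equals
\begin{equation}{\rm ev}\,R^s(Fm^s),\qquad
m^s=\prod_{i<j}h(z_i,z_j)^{s_{ij}}\prod_ie^{(2-d_i)\sigma(z_i)}.\label{local}\end{equation}
Near a general configuration the integrand is a product of such
expressions, so (\ref{Tn}) is well defined.

Where $x_i\ne x_j$, the variable $s_{ij}$ does not occur in the poles.
Hence $T_n$ is the ordinary product off the diagonals, it is
independent of the choice of $\mathbf d$, and it satisfies (b). Thus we
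have a system of products with $V=\mathcal F$. It is natural for
isometric embeddings, and for real fields it is conjugated by reversal
of orientation.

On the tori which define ${\rm ev}$ we have $|s_*|\le\eta$. Rescaling
$B(p,r)$ to the unit disc in (\ref{local}) therefore gives, for every
$\eta>0$,
\begin{equation}|T_n(F\,v_1\otimes\cdots\otimes v_n)|_{p,r}\le
C_{\eta}\,r^{\sum(2-d_i)-\eta}\Vert F\Vert_r.\label{power}\end{equation}
When $n=1$ we may take $\eta=0$.

\begin{definition} Let $T^0_n(F)=T_n(F\,\Phi^{\otimes n})$. For a closed
Riemannian surface $M$, the series (\ref{series}) means
\begin{equation}Z_{\lambda}(M)=\sum_{n\ge0}\frac{(-\lambda)^n}{n!}\langle T^0_n(1)\rangle .\end{equation}
\end{definition}

By (\ref{power}), the system $T^0$ has every exponent $y<2-\Delta$.

\subsection{Convergence}

Nothing was assumed about the growth in $n$ of the constants in
(\ref{PC}). The next theorem shows that factorization controls it.

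\begin{theorem}\label{conv} Consider a family of closed surfaces $M$ of
bounded geometry, and systems of products on them which have exponent
$y$, uniformly in the family for each $n$. Fix constants
$m_1,m_2,\dots$. There is a constant $C$ such that for all $R\ge1$,
\begin{equation}\sum_{n\ge0}\frac{R^n}{n!}\sup|\langle T_n(f_1\otimes\cdots\otimes f_n)\rangle|
\le\exp\big(CR^{2/y}{\rm Area}(M)\big),\end{equation}
where the supremum is over all $f_i$ with $|f_i|\le1$ and
$|\nabla^kf_i|\le m_k$.
\end{theorem}

\begin{proof} In this proof discs are metric discs. For each $r\le1$
choose a maximal $r$-separated set $\mathcal N_r\subset M$, whose points
we call sites. Choose a partition of unity $\eta_a\ge0$, $a\in\mathcal
N_r$, with $\eta_a$ supported in $B(a,2r)$ and
$|\nabla^k\eta_a|\le c_kr^{-k}$, where $c_0=1$. Let $\nu$ bound the
number of sites in any disc of radius $4r$.

A \emph{bump} at $a$ is a $V$-valued function $f$ supported in $B(a,2r)$
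with $|\nabla^kf|\le M_kr^{-k}$ for all $k$. Here $M_0=1$, and we choose
the $M_k$ successively so that
$M_k\ge\sum_{j<k}\binom kjM_jc_{k-j}$, and so that $f_i\eta_a$ is a bump
whenever $f_i$ is as in the theorem. By the Leibniz rule, if $f$ is a
bump at $a\in\mathcal N_r$ and $b\in\mathcal N_{r'}$, $r'\le r$, then
$\frac12f\eta_b$ is a bump at $b$.

Call two sites of $\mathcal N_r$ adjacent if their distance is at most
$10r$. For each connected $X\subset\mathcal N_r$, choose a domain $U_X$
which lies between the $3r$- and $4r$-neighborhoods of $X$, as in (3) of
Appendix A at scale $r$. Write $\Vert\cdot\Vert_X$ for
$\Vert\cdot\Vert_{U_X,r}$. The domains belonging to different components
of a set of sites are at least $2r$ apart.

We claim that there are constants $A,B\ge1$ with the following property.
If $f_i$ is a bump at $a_i\in\mathcal N_r$, and $X=\{a_1,\dots,a_n\}$ is
connected, then
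\begin{equation}\Vert T_n(f_1\otimes\cdots\otimes f_n)\Vert_X\le
(Ar^y)^n\,B^{-|X|-2\nu}\prod_{a\in X}n_a!,\label{claim}\end{equation}
where $n_a$ is the number of $i$ with $a_i=a$. Let $Q_n$ be the supremum
of the ratio of the left side to the right side, over all $r\le1$ and
all other choices. By (\ref{PCU}), $Q_n$ is finite. Assume that
$Q_m\le1$ for $m<n$.

Fix $\Lambda\ge40\nu$ so large that $4\nu\Lambda^{-y}\le\frac12$, and put
$r'=r/\Lambda$. Insert the partition of unity at scale $r'$ in each
variable. We get a sum over $b_1,\dots,b_n\in\mathcal N_{r'}$, with $b_i$
within $2r+2r'$ of $a_i$. Let $Y_1,\dots,Y_k$ be the components of
$\{b_1,\dots,b_n\}$. The corresponding term factorizes over these
components, and we need three estimates.

First, the complement of the $U_{Y_j}$ in $U_X$ has bounded geometry and
area $O(\Lambda^2|X|)$ at scale $r'$. Passing from scale $r'$ to scale $r$
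multiplies norms on $U_X$ by $\Lambda^{-c\chi/6}$, where the Euler
characteristic $\chi$ of $U_X$ is $O(|X|)$. So by (\ref{prod}), there is a
constant $B_1$ such that
\begin{equation}\Vert O_1\cdots O_k\Vert_X\le B_1^{|X|}\prod_j\Vert O_j\Vert_{Y_j}.\label{e1}\end{equation}

Second, walking around a spanning tree gives a path through $Y_j$ of
length at most $20r'|Y_j|$. Hence at most $\nu(1+20|Y_j|/\Lambda)$ sites of
$\mathcal N_r$ lie within $3r$ of $Y_j$. Every site of $X$ is this close
to some $Y_j$, so
\begin{equation}2|X|\le\sum_j(|Y_j|+2\nu).\label{e2}\end{equation}

Third, let $n_{ab}$ be the number of $i$ with $(a_i,b_i)=(a,b)$, and let
$n'_b=\sum_an_{ab}$. A given array $(n_{ab})$ comes from $\prod
n_a!/\prod n_{ab}!$ choices of the $b_i$. At most $\nu$ sites $a$ can be
paired with a given $b$, so $\prod n'_b!\le\nu^n\prod n_{ab}!$. There are
$O(\Lambda^2|X|)$ possible pairs $(a,b)$, and hence at most $2^nB_2^{|X|}$
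arrays, for a constant $B_2$. Thus
\begin{equation}\sum_{b_1,\dots,b_n}\prod_bn'_b!\le(2\nu)^nB_2^{|X|}\prod_an_a!.\label{e3}\end{equation}

Take $B=B_1B_2$. If $k\ge2$, the induction hypothesis applies to each
component. If $k=1$, we use the definition of $Q_n$. By
(\ref{e1})--(\ref{e3}), the left side of (\ref{claim}) is at most
\begin{equation}\max(1,Q_n)\,(2Ar^y\Lambda^{-y})^n\,B_1^{|X|}B^{-2|X|}\,
(2\nu)^nB_2^{|X|}\prod_an_a!.\end{equation}
In other words,
\begin{equation}Q_n\le2^{-n}B^{2\nu}\max(1,Q_n).\label{rec}\end{equation}
The constant $B$ does not depend on $A$. Choose $n_0$ with
$2^{n_0}>B^{2\nu}$, and then choose $A$ so large that $Q_n\le1$ for
$n\le n_0$. For $n>n_0$, (\ref{rec}) and the finiteness of $Q_n$ give
$Q_n\le1$. This proves the claim.

Now let the $f_i$ be as in the theorem, and insert the partition of unity
at scale $r$. Apply (\ref{claim}) to each component and (\ref{prod}) with
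$U=M$. The sum of $\prod n_a!$ over all $(a_1,\dots,a_n)$ is at most
$n!\,2^{n+|\mathcal N_r|}$. The factor $r^{c\chi(M)/6}$ from the change of
scale can be absorbed in the exponential, and we find
\begin{equation}|\langle T_n(f_1\otimes\cdots\otimes f_n)\rangle|\le
n!\,(2Ar^y)^n\exp\big(Cr^{-2}{\rm Area}(M)\big).\end{equation}
It remains to choose $r^{-y}=4AR$ and sum over $n$. \qed
\end{proof}

\begin{corollary}\label{entire} For every closed Riemannian surface $M$,
$Z_{\lambda}(M)$ is an entire function of $\lambda$. If $0<y<2-\Delta$,
then on each family of bounded geometry
\begin{equation}|Z_{\lambda}(M)|\le\exp\big(C(1+|\lambda|)^{2/y}{\rm Area}(M)\big).\label{growth}\end{equation}
The conformal theory is the short distance limit: as $\rho\downarrow0$,
\begin{equation}\rho^{-c\chi(M)/6}Z_{\lambda}(M,\rho^2g)=Z(M,g)+O(\rho^y).\label{UV}\end{equation}
\end{corollary}

\begin{proof} The first two statements are Theorem \ref{conv} for $T^0$.
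Replacing $g$ by $\rho^2g$ multiplies $m^s$ in (\ref{local}) by
$\rho^{s_*+\sum(2-d_i)}$. So the products for the metric $\rho^2g$, divided
by $\rho^{ny}$, form a system on $(M,g)$ which has exponent $y$ uniformly
in $\rho\le1$. Theorem \ref{conv} then gives (\ref{UV}). \qed
\end{proof}

\begin{remark} Theorem \ref{conv} applies equally when $\lambda\Phi$ is
replaced by any smooth $\mathcal F$-valued function on $M$. Hence the
generating function for correlations of relevant fields is also entire.
It applies as well to any other renormalization prescription which is
local and respects power counting in the sense of Definition
\ref{system}.
\end{remark}

\section{Boundaries, Operators, and Sewing}\label{sew}

\begin{theorem}\label{main} For every real $\lambda$ there is a unitary
quantum field theory, in the sense of Definition \ref{qft}, whose value on
each closed Riemannian surface $M$ is $Z_{\lambda}(M)$.
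\end{theorem}

We cannot simply integrate the products up to the boundary. When
$\Delta\ge3/2$, even the first order term has infinite norm in $\mathcal
H$.

The proof has four parts. In the first we modify the products so that they
vanish near a given curve, which we call the seam. In the second we choose
the modification so that its effect disappears in the limit, when the seam
is a straight line. In the third we show that the same choice works for
curved seams, including the boundary of a surface inside its double. In
the fourth we construct the Hilbert spaces.

\subsection{Part 1. Removing the interaction near a seam}

Fix $0<y<2-\Delta$ and $0<\delta<\min(y,1)$. Choose numbers
$2-\Delta>y_1>y_2>\cdots>y$, and put $a_n=ny_n$, so that
$a_k+a_l>a_{k+l}$. We can arrange that
\begin{equation}e(n,d)=a_n-\delta-1+d\end{equation}
is nonzero for all $n$ and all eigenvalues $d<1$ of $L$.

Fix real, smooth, even functions $\vartheta$ and $u$ on $\mathbb R$. We
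require that $\vartheta(t)=0$ for $|t|\le1$ and $\vartheta(t)=1$ for
$|t|\ge2$, and that $u$ be supported in $1\le|t|\le2$ with $\int u=1$. The
parameter $\epsilon$ will run through the small powers of $\frac12$.

In Part 2 we will choose real vectors $v_m=v_m(\epsilon)\in\mathcal F_1$,
the counterterms, whose components $v_{m,d}$ of dimension $d$ satisfy
\begin{equation}\Vert v_{m,d}\Vert\le C\epsilon^{a_m-1+d},\qquad
v_{m,d}=0\ \ \mbox{if}\ \ e(m,d)>0.\label{ct}\end{equation}
In particular only finitely many are nonzero. Let $t$ be the distance to
the seam $S$, and put
\begin{equation}J_1=\vartheta(t/\epsilon)\Phi+\epsilon^{-1}u(t/\epsilon)v_1,\qquad
J_m=\epsilon^{-1}u(t/\epsilon)v_m\quad(m\ge2).\end{equation}
Define
\begin{equation}T^{\epsilon}_n(F)=\sum_{\mathcal P}T_{|\mathcal P|}\Big(F_{\mathcal P}
\bigotimes_{I\in\mathcal P}J_{|I|}\Big).\label{Teps}\end{equation}
The sum is over the partitions $\mathcal P$ of $\{1,\dots,n\}$, and
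$F_{\mathcal P}$ is obtained from $F$ by setting the variables in each
block equal.

This is a system of products, because a block which joins two separated
groups of variables contributes zero. Its observables are supported in
$\{t\ge\epsilon\}$, and it agrees with $T^0$ on $\{t>2\epsilon\}$. It
involves the metric only on $M\setminus S$.

For $r=O(\epsilon)$ we have, uniformly in $\epsilon$,
\begin{equation}|T^{\epsilon}_n(F)|_{p,r}\le Cr^{a_n}\Vert F\Vert_r.\label{core}\end{equation}
Indeed, in (\ref{power}) a counterterm $v_{m,d}$ contributes a factor
$\epsilon^{a_m-2+d}r^{2-d}$. This is $O(r^{a_m})$, since $a_m<2-d$ whenever
$v_{m,d}\ne0$. For a partition with several blocks, the loss $r^{-\eta}$ is
absorbed by the strict inequality $a_k+a_l>a_{k+l}$.

At larger scales we decompose test functions according to the distance
from the curve $S^{(n)}=\{(x,\dots,x):x\in S\}$. A \emph{piece of scale}
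$\rho\ge\epsilon$ is a test function supported in a product of discs whose
radius is a small fixed multiple of $\rho$, at a distance from $S^{(n)}$
comparable to $\rho$. When $\rho=\epsilon$ we allow any distance
$O(\epsilon)$. By Lemma \ref{cut}, each piece is of one of three kinds:

(i) $\rho=O(\epsilon)$;

(ii) the variables fall into two or more groups, in separated discs of
radius comparable to $\rho$;

(iii) all the variables lie in one disc, whose distance from $S$ is
comparable to $\rho$ and greater than $3\epsilon$.

\subsection{Part 2. A straight seam}

\begin{proposition}\label{flat} Let $S$ be the real axis in the flat plane.
The counterterms can be chosen, subject to (\ref{ct}), so that for all $n$,
all $r\le1$, and all $F$ supported in some $B(p,r)^n$,
\begin{equation}|(T^{\epsilon}_n-T^0_n)(F)|_{p,r}\le
Cr^{a_n}\min(1,\epsilon/r)^{\delta}\Vert F\Vert_r.\label{flatest}\end{equation}
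\end{proposition}

\begin{proof} Suppose that $v_1,\dots,v_{n-1}$ have been chosen and that
(\ref{flatest}) holds in lower orders. Let $D$ be $T^{\epsilon}_n-T^0_n$,
computed with $v_n=0$.

If $G$ is a piece of scale $\rho$, then $D(G)$ has norm
$O(\rho^{a_n}(\epsilon/\rho)^{\delta}\Vert G\Vert_{\rho})$ on any disc of
radius comparable to $\rho$ which contains its support with room to spare.
In case (i) this follows from (\ref{core}) and (\ref{power}). In case (ii)
both systems factorize, and their difference is a sum of products each of
which contains a factor $T_m^{\epsilon}-T_m^0$ with $m<n$. In case (iii),
$D(G)=0$.

Put $\xi=\frac1n\sum{\rm Re}\,z_i$ and $\varrho^2=\sum|z_i-\xi|^2$, so that
$\varrho$ is the distance to $S^{(n)}$. Let
$\theta_{\rho}=\theta(\varrho/\rho)$, where $\theta$ is a smooth real function
equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Put
$\psi_{\epsilon}=\theta_{\epsilon}$, and
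$\psi_{\rho}=\theta_{\rho}-\theta_{\rho/2}$ for
$\rho=2\epsilon,4\epsilon,\dots$, with $\rho\le\frac1{10}$. Let $\zeta$ be a
smooth real function supported in $[-\frac12,\frac12]$ with integral $1$. For
$x\in\mathbb R$ define
\begin{equation}D_{\rho,x}(F)=\rho^{-1}D\big(F\,\psi_{\rho}\,\zeta((\xi-x)/\rho)\big).\end{equation}
Then $D(F\psi_{\rho})=\int D_{\rho,x}(F)\,dx$. The observable $D_{\rho,x}(F)$
is supported in $B(x,\rho)$. It comes from boundedly many pieces, so
\begin{equation}|D_{\rho,x}(F)|_{x,\rho}\le
C\rho^{a_n-1}(\epsilon/\rho)^{\delta}\Vert F\Vert_{\rho}.\label{Drho}\end{equation}

Let $b_{\rho}\in\mathcal F_1$ be the vector such that the state of
$D_{\rho,x}(1)-b_{\rho}(x)$ on $B(x,2\rho)$ has no components with $L<1$. By
translation invariance it is independent of $x$. It is real, since everything
is symmetric under reflection in $S$. By (\ref{Drho}),
\begin{equation}\Vert b_{\rho,d}\Vert\le C\epsilon^{\delta}\rho^{e(n,d)}.\end{equation}
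We define $v_{n,d}=-\sum_{\rho}b_{\rho,d}$ if $e(n,d)<0$, and $v_{n,d}=0$
otherwise. Then (\ref{ct}) holds. Summing a geometric series, we have in both
cases, for $10\epsilon\le r\le1$,
\begin{equation}\Big\Vert v_{n,d}+\sum_{\rho\le r/10}b_{\rho,d}\Big\Vert\le
C\epsilon^{\delta}r^{e(n,d)}.\label{tuned}\end{equation}

It remains to verify (\ref{flatest}). By (\ref{core}) and (\ref{power}) we may
assume $r\ge10\epsilon$. We may also assume that $B(p,r)$ meets the strip
$t\le2\epsilon$, and that $\Vert F\Vert_r=1$. Write $F(z)$ for
$F(z,\dots,z)$.

The function $F(1-\sum_{\rho\le r/10}\psi_{\rho})$ is a sum of boundedly many
pieces of scale $r$, so its contribution satisfies the required bound. For
$\rho\le r/10$ we have
\begin{equation}|D_{\rho,x}(F)-F(x)b_{\rho}(x)|_{p,r}\le
C\,\frac{\rho}{r}\,\rho^{a_n-1}(\epsilon/\rho)^{\delta}.\end{equation}
Here the factor $\rho/r$ comes from the smoothness of $F$ when we replace it by
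the constant $F(x)$, and from (\ref{incl}) with $d=1$ when we replace
$D_{\rho,x}(1)$ by $b_{\rho}(x)$. Only an interval of $x$ of length $O(r)$
contributes. Since $a_n>\delta$, integrating over $x$ and summing over $\rho$
gives $O(r^{a_n}(\epsilon/r)^{\delta})$.

The counterterm $v_n$ enters (\ref{Teps}) only through the term
\begin{equation}\int F(z)\,\epsilon^{-1}u(t/\epsilon)\,v_n(z)\,d^2z.\end{equation}
Its part of dimension $d$ differs from $\int F(x)v_{n,d}(x)\,dx$ by an
observable of norm at most
$C(\epsilon/r)\,r^{1-d}\epsilon^{a_n-1+d}\le C\epsilon^{a_n}$, which is also
acceptable. What is left is
\begin{equation}\int F(x)\Big(v_n+\sum_{\rho\le r/10}b_{\rho}\Big)(x)\,dx.\end{equation}
By (\ref{tuned}), its part of dimension $d$ has norm at most
$Cr^{1-d}\epsilon^{\delta}r^{e(n,d)}=Cr^{a_n}(\epsilon/r)^{\delta}$. \qed
\end{proof}

The counterterms are now fixed.

\subsection{Part 3. Curved seams}

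\begin{proposition}\label{curved} Let $M$ be a closed Riemann surface, $S$ a
union of disjoint smooth circles in $M$, and $g$ a continuous conformal metric
which is smooth up to $S$ from each side.

(a) The systems $T^{\epsilon}$ have exponent $y$, uniformly in $\epsilon$.

(b) Near a component of $S$ across which $g$ is smooth, $T^{\epsilon}_n\to T^0_n$
as distributions when $\epsilon\to0$.
\end{proposition}

\begin{proof} Work in a holomorphic chart, in which $S$ has the arclength
parameterization $\gamma(x)$. Put
\begin{equation}\Gamma_x(w)=\gamma(x)+\gamma'(x)(w-x).\end{equation}
Let $T^{\flat}$ be the modified system of Proposition \ref{flat}, and let
$T^{\epsilon,x}$ be its image under $\Gamma_x$. Thus $T^{\epsilon,x}$ is the
system defined by the flat metric which agrees with $g$ at $\gamma(x)$, with the
tangent line as seam. We prove by induction on $n$ that, for small $r$,
\begin{equation}|(T^{\epsilon}_n-T^{\epsilon,x}_n)(F)|_{p,r}\le Cr^{a_n+1}\Vert F\Vert_r
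\label{tangent}\end{equation}
whenever $|p-\gamma(x)|=O(r)$ and $\epsilon=O(r)$.

By Proposition \ref{flat}, (\ref{tangent}) implies the bound (\ref{core}) for
these discs. Any other disc either has $r=O(\epsilon)$ or misses the strip
$t\le2\epsilon$, and for those the bound is known. So (\ref{tangent}) proves (a).

First let $G$ be a piece of scale $\rho$ which lies within $O(\rho)$ of
$\gamma(x')$. We claim that
\begin{equation}(T^{\epsilon}_n-T^{\epsilon,x'}_n)(G)=O(\rho^{a_n+1}\Vert G\Vert_{\rho}).\label{piece}\end{equation}
In case (ii) this follows from factorization and the induction hypothesis. In
cases (i) and (iii), we write both terms using (\ref{Teps}) and (\ref{local}).
For two points on opposite sides of $S$ we may use the same function $\mathbf d$
in both. On each side $g$ is smooth and agrees with the flat metric at
$\gamma(x')$, and the distances to $S$ and to its tangent line agree to first
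order at $\gamma(x')$. So the functions $m^s$ and $J_m$ in the two terms differ
by relative errors $O(\rho)$ in the norms $\Vert\cdot\Vert_{\rho}$. The estimates
which gave (\ref{power}) and (\ref{core}) now give (\ref{piece}).

To sum over the pieces we need one distribution which is close to all the
$T^{\epsilon,x'}_n$. With $\xi=\frac1n\sum{\rm Re}\,w_i$, the map
$w\mapsto(\Gamma_{\xi}w_1,\dots,\Gamma_{\xi}w_n)$ is a diffeomorphism onto a
neighborhood of an arc of $S^{(n)}$. For $F$ supported there, put
\begin{equation}\tilde T(F)=\int F(\Gamma_{\xi}w_1,\dots,\Gamma_{\xi}w_n)\,
(\Gamma_{\xi})_*T^{\flat}_n(w)\,dw.\end{equation}
To evaluate this on a domain, we take the state of $T_n^{\flat}$ on a small disc
$B$ containing the $w_i$, and apply the inclusion of $\Gamma_{\xi}(B)$ in that
domain. By the sewing axiom the choice of $B$ is immaterial. The inclusion is a
smooth operator valued function of $\xi$, and by Fourier expansion our bounds for
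$T^{\flat}_n$ extend to operator valued test functions.

For $w_i$ within $O(r)$ of $x$, and in units of $r$, the map
$\Gamma_x^{-1}\Gamma_{\xi}$ differs from the identity by $O(r)$, together with all
its derivatives. By Proposition \ref{flat} and (\ref{PCU}), it follows that
\begin{equation}|(\tilde T-T^{\epsilon,x}_n)(F)|_{p,r}\le Cr^{a_n+1}\Vert F\Vert_r
\label{tilde}\end{equation}
for every $x$ and every small $r$, when $|p-\gamma(x)|=O(r)$.

Now write $F=F'+F''$, where $F'$ is supported within a small fixed multiple of $r$
from $S^{(n)}$, and $F''$ is a sum of boundedly many pieces of scale comparable to
$r$. (If $r=O(\epsilon)$, take $F'=0$.) For $F''$, (\ref{tangent}) is
(\ref{piece}). A Whitney decomposition writes $F'$ as a sum of $O(r/\rho)$ pieces
of each dyadic scale $\rho\in[\epsilon,r]$. By (\ref{piece}) and (\ref{tilde}),
$T_n^{\epsilon}-\tilde T$ is $O(\rho^{a_n+1}\Vert F\Vert_r)$ on each of them. Using
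(\ref{incl}),
\begin{equation}|(T^{\epsilon}_n-\tilde T)(F')|_{p,r}\le
C\sum_{\rho\le r}\frac r{\rho}\,\rho^{a_n+1}\Vert F\Vert_r\le Cr^{a_n+1}\Vert F\Vert_r.\end{equation}
One more application of (\ref{tilde}) completes the induction.

For (b) we again use induction on $n$. Fix $F$ and a small $r$. Write $F$ as a
function which vanishes near $S^{(n)}$, plus $O(1/r)$ functions supported in sets
$B(\gamma(x),r)^n$. On the first, $T^{\epsilon}_n\to T^0_n$ by factorization and
induction. Since $g$ is smooth, (\ref{local}) shows that (\ref{tangent}) holds for
$\epsilon=0$ as well. By Proposition \ref{flat}, the upper limit of the norm of
$T^{\epsilon}_n-T^0_n$ on each of the other terms is then $O(r^{a_n+1})$. The total
is $O(r^{a_n})$, and $r$ is arbitrary. \qed
\end{proof}

\subsection{Part 4. The Hilbert spaces}

Fix a real $\lambda$. We parameterize boundary circles proportionally to arclength.
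Rotations act unitarily, so this gives a Hilbert space $\mathcal H(S)$ which is
intrinsic to an oriented Riemannian $1$-manifold $S$.

Let $\Sigma$ be a compact Riemannian surface, and $S'$ a possibly empty union of
disjoint circles in its interior. Using $\partial\Sigma\cup S'$ as the seam, put
\begin{equation}Z^{\epsilon}(\Sigma;S')=\sum_{n\ge0}\frac{(-\lambda)^n}{n!}\,
T^{\epsilon}_n(1)_{\Sigma}\in\mathcal H(\partial\Sigma),\qquad
Z^{\epsilon}(\Sigma)=Z^{\epsilon}(\Sigma;\emptyset).\end{equation}

The double $\hat\Sigma$ is a closed Riemann surface, and its metric is as in
Proposition \ref{curved}. To apply Theorem \ref{conv} on $\hat\Sigma$, we compute
conformal amplitudes in a smooth conformal metric. This changes all expectations
by one constant factor.

Let $f$ be a cutoff function on $\Sigma$ which vanishes near $\partial\Sigma$ and
equals $1$ at distance $\ge\epsilon/2$ from it, and let $\bar f$ be its mirror
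image. Since $\Phi$ and the counterterms are real,
\begin{equation}\Vert T^{\epsilon}_n(1)_{\Sigma}\Vert^2={\rm const}\,
\langle T^{\epsilon}_{2n}(f^{\otimes n}\otimes\bar f^{\otimes n})\rangle_{\hat\Sigma}.\end{equation}
So by Theorem \ref{conv} the series converges absolutely for each $\epsilon$. It is
clear that $Z^{\epsilon}$ respects isometries, disjoint unions, and reversal of
orientation, and that $Z^{\epsilon}(M)=Z_{\lambda}(M)$ if $M$ is closed.

\begin{proposition}\label{approx} The norms $\Vert Z^{\epsilon}(\Sigma)\Vert$ are
bounded as $\epsilon\to0$. If interior circles divide $\Sigma$ into $\Sigma_1$ and
$\Sigma_2$, then
\begin{equation}\Vert Z^{\epsilon}(\Sigma)-Z^{\epsilon}(\Sigma_2)\circ Z^{\epsilon}(\Sigma_1)\Vert\to0.
\label{almost}\end{equation}
\end{proposition}

\begin{proof} Let $S$ be the union of the dividing circles. By factorization and
the binomial theorem,
$Z^{\epsilon}(\Sigma_2)\circ Z^{\epsilon}(\Sigma_1)=Z^{\epsilon}(\Sigma;S)$. In the
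same way, because $\lambda$ is real,
\begin{equation}\langle Z^{\epsilon}(\Sigma;S''),Z^{\epsilon}(\Sigma;S')\rangle=
{\rm const}\sum_n\frac{(-\lambda)^n}{n!}\langle T^{\epsilon}_n(1)\rangle_{\hat\Sigma},
\label{gram}\end{equation}
where the seam in $\hat\Sigma$ consists of $S'$, $\partial\Sigma$, and the mirror
image of $S''$. By Proposition \ref{curved}(a) and Theorem \ref{conv}, the series on
the right is bounded, and converges, uniformly in $\epsilon$. This proves the first
statement.

Now let each of $S'$ and $S''$ be either $S$ or empty. For fixed $n$, the four
resulting values of $\langle T^{\epsilon}_n(1)\rangle$ differ by $o(1)$. Indeed, by
Lemma \ref{cut} it is enough to consider products in which each factor is supported
in a small disc. Factors near $S$ or its mirror image converge by Proposition
\ref{curved}(b). The other factors are bounded, and are the same in all four cases.
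Hence the four inner products (\ref{gram}) differ by $o(1)$, and expanding the
square of the norm gives (\ref{almost}). \qed
\end{proof}

Fix a nonprincipal ultrafilter $\omega$ on the set of values of $\epsilon$. For a
Hilbert space $\mathcal K$, let $\mathcal K^{\omega}$ be the Hilbert space of bounded
sequences in $\mathcal K$, modulo those whose norms tend to zero along $\omega$.
There are isometric embeddings
\begin{equation}\mathcal K_1^{\omega}\otimes\cdots\otimes\mathcal K_m^{\omega}\subset
(\mathcal K_1\otimes\cdots\otimes\mathcal K_m)^{\omega}.\label{ultra}\end{equation}
They commute with the contraction of two tensors. This is clear for elementary
tensors, and follows in general from (\ref{CS}). Let $\mathcal Z(\Sigma)\in\mathcal
H(\partial\Sigma)^{\omega}$ be the class of the sequence $Z^{\epsilon}(\Sigma)$. We
have to show that it lies in the left side of (\ref{ultra}).

First let $\Sigma$ be a cylinder, viewed as a morphism between two circles. By
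(\ref{almost}), $Z^{\epsilon}(\Sigma)$ is within $o(1)$ of a product of two operators
with bounded Hilbert-Schmidt norms. This product has trace norm at most a constant
$K$. It is therefore within $KN^{-1/2}$, in Hilbert-Schmidt norm, of an operator of
rank $N$. A bounded sequence of operators of rank $N$ represents a sum of $N$
elementary tensors. Hence $\mathcal Z(\Sigma)$ is a Hilbert-Schmidt operator between
the two ultrapowers.

Let $S$ be a connected object, with signed distance function $t$, and let
$C^-_{\tau}=\{-\tau\le t\le0\}$ and $C^+_{\tau}=\{0\le t\le\tau\}$. We define
\begin{equation}\mathcal H_{\lambda}(S)\subset\mathcal H(S)^{\omega}\end{equation}
to be the closed span of the ranges of $\mathcal Z(C^-_{\tau})$ and $\mathcal
Z(C^+_{\tau})^*$, for small $\tau$. By (\ref{almost}) these ranges increase as $\tau$
decreases. Hence $\mathcal H_{\lambda}(S)$ is separable, and depends only on the germ,
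in a natural way. Passing to $S^*$ interchanges the two families of operators, so
$\mathcal H_{\lambda}(S^*)=\mathcal H_{\lambda}(S)$. For a general object we take the
tensor product over its components.

Now let $\Sigma:S_0\to S_1$ be any morphism, and cut off a collar along each boundary
circle. Up to $o(1)$, $Z^{\epsilon}(\Sigma)$ is the contraction of the amplitudes of
the collars with a bounded sequence of vectors. Approximate the class of each collar
by a finite sum of elementary tensors whose outer factors lie in the corresponding
space $\mathcal H_{\lambda}$ or its conjugate. The contraction then becomes a finite
combination of tensor products of such factors. Its coefficients are bounded, so they
converge along $\omega$. It follows that
\begin{equation}\mathcal Z(\Sigma)\in\mathcal H_{\lambda}(S_1)\otimes
\overline{\mathcal H_{\lambda}(S_0)},\end{equation}
i.e.\ $\mathcal Z(\Sigma)$ is a Hilbert-Schmidt operator $\mathcal
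H_{\lambda}(S_0)\to\mathcal H_{\lambda}(S_1)$.

By (\ref{almost}), $\mathcal Z$ takes sewing to contraction, and in particular to
composition. Every morphism is a composite of two others, so $\mathcal Z(\Sigma)$ is
trace class. If $\Sigma=\Sigma_2\circ\Sigma_1$ is a morphism from $S$ to itself, the
trace of $\mathcal Z(\Sigma)$ is the contraction of $\mathcal Z(\Sigma_1)$ and
$\mathcal Z(\Sigma_2)$ along all their boundary circles. By (\ref{almost}) this is
$Z_{\lambda}$ of the closed surface obtained by sewing. The remaining axioms already
hold for each $Z^{\epsilon}$. Theorem \ref{main} is proved.

\subsection{Energy levels}

\begin{corollary}\label{levels} Let $S_{\ell}$ be the product germ along a circle of
length $\ell$. For real $\lambda$ the space $\mathcal H_{\lambda}(S_{\ell})$ is nonzero,
and the flat cylinder of height $\tau$ acts on it by $e^{-\tau H_{\lambda}}$, where
$H_{\lambda}$ is self-adjoint, bounded below, and has discrete spectrum. We have
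$H_0=\frac{2\pi}{\ell}(L-\frac c{12})$. Near any real value of $\lambda$, and in
particular near $0$, the eigenvalues issuing from a given level are given by
convergent power series.
\end{corollary}

\begin{proof} Let $A_{\tau}$ be the operator of the cylinder, and let
$Z_{\lambda}(\tau,\ell)={\rm tr}\,A_{\tau}$ be the partition function of the
rectangular torus. The $A_{\tau}$ form a semigroup of compact self-adjoint operators
whose ranges span $\mathcal H_{\lambda}(S_{\ell})$. They therefore have a common
eigenbasis, with positive eigenvalues which are multiplicative in $\tau$. By
(\ref{growth}) these are bounded for $1\le\tau\le2$, so they are exponential functions
of $\tau$. This defines $H_{\lambda}$. For $\lambda=0$ the sequences $Z^{\epsilon}$ are
constant, and we recover $\mathcal H$ and the conformal Hamiltonian.

Suppose that $\mathcal H_{\lambda}(S_{\ell})=0$. Then
$Z_{\lambda}(\ell,\tau)=Z_{\lambda}(\tau,\ell)=0$, so $\mathcal H_{\lambda}(S_{\tau})=0$
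and $Z_{\lambda}(\tau,\tau)=0$, for all $\tau$. This contradicts (\ref{UV}).

For real $\lambda$ and small $z$,
\begin{equation}\det(1-zA_1)=\exp\Big(-\sum_{j\ge1}\frac{z^j}jZ_{\lambda}(j,\ell)\Big)
=\sum_kp_k(\lambda)z^k.\end{equation}
The $p_k$ are entire. On any compact set of complex $\lambda$, (\ref{growth}) gives
$|Z_{\lambda}(j,\ell)|\le K^j$, and hence $|p_k|\le K^k$. The subharmonic functions
$k^{-1}\log|p_k|$ are thus locally uniformly bounded above. They tend to $-\infty$ on
the real axis, because $A_1$ is trace class. Since the real axis is not polar, they
tend to $-\infty$ locally uniformly in $\mathbb C$.

The determinant is therefore entire in $(z,\lambda)$. For real $\lambda$ its zeros are
the real numbers $e^E$, where $E$ runs through the eigenvalues of $H_{\lambda}$. By
the Weierstrass preparation theorem they are locally given by Puiseux series in
$\lambda$. As all branches are real for real $\lambda$, no fractional powers occur.
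\qed
\end{proof}

\section{Appendix A: Bounded Geometry}

A family of compact Riemannian surfaces has \emph{bounded geometry} if two conditions
hold. The Gaussian curvature, the geodesic curvature of the boundary, and each of their
derivatives must be uniformly bounded. The lengths of the boundary circles, the width
of an embedded collar, and the injectivity radius outside the collar must be uniformly
bounded below.

The length of the boundary and the Euler characteristic are then $O({\rm Area})$. The
metrics $r^{-2}g$, $r\le1$, again form such a family. We use the following standard
facts.

(1) Each surface in the family has an atlas of holomorphic charts onto the unit disc or
half disc, of bounded multiplicity, such that the sets $|z|<\frac12$ still cover and the
logarithms of the conformal factors have bounded derivatives. The coordinate discs
$B(p,r)$ are taken in such charts. Summing the metrics $|dz|^2$, multiplied by radial
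cutoff functions, gives a metric $e^{2\sigma}g$ with all derivatives of $\sigma$ bounded.
By Schwarz reflection this metric extends smoothly to the double, which has bounded
geometry.

(2) For any fixed small mesh, the closed surfaces in the family have triangulations
whose edges have lengths comparable to the mesh, and whose angles are bounded below (see
e.g.\ \cite{BDG}). Take the edges to be geodesic, and then bend them near their ends so
that they are radial in disjoint coordinate discs of a fixed radius around the vertices.
By the Arzel\`a-Ascoli theorem, the triangles, together with the discs at their vertices,
form a precompact family in the $C^{\infty}$ topology.

(3) Let $X$ be a subset of a closed surface in the family. There is a domain $U$, lying
between the neighborhoods of $X$ of radii $3$ and $4$, such that $U$ and its complement
have bounded geometry, with constants independent of $X$. One takes the union of the
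triangles of a fine triangulation which meet the smaller neighborhood, thickens it
slightly, and rounds the corners.

(4) If $g=e^{2\sigma}|dz|^2$, then near the diagonal the distance is $|z-w|$ times a
smooth positive function. Indeed, its square $Q(z,w)$ is smooth, has leading term
$e^{2\sigma(w)}|z-w|^2$, and satisfies
\begin{equation}e^{-2\sigma}\,\partial_zQ\,\partial_{\bar z}Q=Q.\end{equation}
If $a(z-w)^m$ were the lowest purely holomorphic term in its Taylor series at $z=w$, this
equation would give $ma=a$, with $m\ge3$. So there are no such terms, nor any purely
antiholomorphic ones. Hence $Q$ is divisible by $|z-w|^2$ as a smooth function.

\end{document}
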